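\documentclass{article}
\usepackage{amsmath,amssymb}
\title{The Existence of Lagrangian Minimal Surfaces in K\"ahler-Einstein Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\pf}{\noindent{\bf Proof:}\par\medskip\noindent}
\newcommand{\QED}{\begin{flushright}{\bf Q.E.D.}\end{flushright}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\maketitle

\noindent
In a K\"ahler manifold the Lagrangian condition comes from the symplectic form and minimality comes from the metric. Imposing both gives an overdetermined problem in general, but not when the metric is Einstein \cite{B}. If moreover the first Chern class is negative, a Lagrangian minimal submanifold is strictly stable \cite{O} and persists under small deformations of the K\"ahler-Einstein structure (\cite{L2}, \cite{LP}). The basic question is which homology classes contain one. We answer it in complex dimension two. The ambient manifold is always compact, connected and without boundary. Our main result is:

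\vskip.4cm\noindent
{\bf Theorem 3 }
{\it Let $(N,g)$ be a K\"ahler-Einstein surface with negative first Chern class. A class $[A]\in H_2(N,\Z)$ is represented by a Lagrangian minimal immersion of a closed connected oriented surface if and only if $c_1(N)[A]=0$. Every such class contains a sequence of these immersions whose tangent planes become equidistributed in the bundle of oriented Lagrangian planes.}
\vskip.4cm

\noindent
The closest earlier result is due to Y.I.~Lee \cite[Theorem 4]{L2}. It says that if $[A]$ is represented by a finite union of branched Lagrangian minimal surfaces for one K\"ahler-Einstein metric, then the same is true throughout its component of the moduli space. Theorem~3 needs no initial representative, and it gives one connected surface without branch points. Our proof does not use Lee's theorem.

Existence was known in special situations. These include products of hyperbolic surfaces (\cite{S}, \cite{L1}, and \cite{LMN} for a recent count) and vanishing cycles near certain degenerations (\cite{Ru}, \cite{BR}). R.~Schoen and J.~Wolfson \cite{SW} approached the general problem by minimizing area among Lagrangian surfaces. Their minimizers are minimal unless they have cone points. Cone points do occur in K3 surfaces (\cite{W}, see also \cite{GLO}), contrary to the assertion of the preprint \cite{Rem}. As far as we know, it was open whether every K\"ahler-Einstein surface with $c_1<0$ contains even one closed Lagrangian minimal surface.

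We now describe the construction, which is not variational. At a small scale $\delta$ the surface $N$ looks like $\C^2$, where Lagrangian minimal surfaces are holomorphic curves for another complex structure \cite{HL}. Integrating the holomorphic 1-forms of a curve $C_0$ of genus two gives a periodic example. Rolling a copy of it, scaled by $\delta$, along $N$ defines a connection on $C_0\times E\to C_0$, where $\pi:E\to N$ is the unitary frame bundle. Because the curvature of $N$ has type $(1,1)$, this connection can be made flat to any order in $\delta$, with volume preserving holonomy. A map from a finite cover of $C_0$ to $E$ which follows the connection up to $O(\delta^5)$ is called almost horizontal (Definition~1). The negative Ricci curvature provides a maximum principle whose constants do not depend on the degree of the cover, and we obtain:

\vskip.4cm\noindent
{\bf Theorem 1 }
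{\it Let $w:\Sigma\to E$ be almost horizontal. For small $\delta$ there is a Lagrangian minimal immersion $v:\Sigma\to N$ with $\|v-\pi w\|_{C^1}=O(\delta^2)$.}
\vskip.4cm

\noindent
The difficulty is to find closed almost horizontal surfaces. One can approximate the holonomy by permutations of a fine net in $E$, but these miss the relation of the surface group by a small error. Closing up regardless would create branch points, where the proof of Theorem~1 breaks down. We write the error instead as a product of commutators, and place these on handles along which the holonomy is trivial to high order. Further handles of this kind let us prescribe the homology class and connect the surface:

\vskip.4cm\noindent
{\bf Theorem 2 }
{\it If $c_1(N)[A]=0$, there are almost horizontal maps $w:\Sigma\to E$ with $\Sigma$ connected and $(\pi w)_*[\Sigma]=[A]$. They become equidistributed in $E\times C_0$ as $\delta\to0$.}
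\vskip.4cm

\noindent
Several ingredients are borrowed. The recursion which flattens the connection is the one used in \cite{Ch} and \cite{GM}. The approximation by permutations is due to P.~Lax \cite{Lax}, and Lemma~7 is an elementary form of the isoperimetric inequality of \cite{FF}. Closed surfaces were assembled from equidistributed pieces, in a different way, by J.~Kahn and V.~Markovic \cite{KM}.

The paper is arranged as follows. Section~1 collects facts about the frame bundle, and section~2 constructs the connection. Theorem~1 is proved in section~3. Section~4 treats the permutations, which are used in section~5 to prove Theorem~2. Section~6 contains the proof of the main theorem and its consequences.

\section{The frame bundle}

Scale the metric so that $Ric=-g$. Then $\omega=g(J\cdot,\cdot)$ represents $-2\pi c_1(N)$. Let $E$ be the bundle of unitary frames $e=(e_1,e_2):\C^2\to T_pN$. It is a closed connected 8-manifold. Give it the metric defined by the Levi-Civita connection and a bi-invariant metric on $U(2)$, and let $\mu$ be its volume, normalized to have mass one.

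Let $X_1,X_2,X_3,X_4$ be the horizontal vector fields which project at $e$ to $e_1,e_2,Je_1,Je_2$. The bracket $[X_i,X_j]$ is the vertical field given by the curvature, and the bracket of $X_i$ with a generator of the $U(2)$ action is horizontal. Hence each $X_i$ preserves $\mu$. The curvature is unchanged when $J$ is applied to both arguments, so
\begin{equation}\label{bracket}
[X_1,X_2]=[X_3,X_4].
\end{equation}

The quotient $Y=E/SU(2)$ is the unit circle bundle of the canonical bundle. It carries the circle action $R_t$, the connection form $\alpha$, and the tautological 2-form $\Omega$, which equals $dz_1\wedge dz_2$ in the frame $e$. We write $\pi$ for both projections to $N$, and use the same letter for a form and its pull back to $Y$ or $E$. If $s$ is a local holomorphic 2-form without zeros, then $\Omega=e^{it}s/|s|$ and $\alpha=dt+i(\bar\partial-\partial)\log|s|$. So $d\alpha$ is the Ricci form, and
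\begin{equation}\label{structure}
R_t^*\Omega=e^{it}\Omega,\qquad d\Omega=i\alpha\wedge\Omega,\qquad d\alpha=-\omega .
\end{equation}

\begin{lemma}
Let $\Sigma$ be a closed oriented surface and $u:\Sigma\to Y$ a smooth map. If $u^*\alpha=0$ and $u^*\Omega$ is real and positive, then $v=\pi u$ is a Lagrangian minimal immersion.
\end{lemma}
\pf
The map $v$ is an immersion because $u^*\Omega\neq0$, and it is Lagrangian by (\ref{structure}). On an orthonormal pair of vectors $|\Omega|\le1$, with equality for Lagrangian planes. So $u^*\Omega$ is the area form of $v$. Lift a variation $v_t$ of $v$ to a variation $u_t$ of $u$. Then ${\rm area}(v_t)\geq\int u_t^*{\rm Re}\,\Omega$, with equality at $t=0$. The right side is stationary at $t=0$, since $d\,{\rm Re}\,\Omega=-\alpha\wedge{\rm Im}\,\Omega$ and both factors vanish on $u$. Hence the area is stationary.
\QED

\begin{lemma}
The image of $H_2(E,\Z)\to H_2(N,\Z)$ is the kernel of $c_1(N)$.
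\end{lemma}
\pf
The fiber of $E\to Y$ is $S^3$, so $H_2(E,\Z)\to H_2(Y,\Z)$ is onto. Now apply the Gysin sequence of $Y\to N$.
\QED

\section{The approximately flat connection}

Fix a Riemann surface $C_0$ of genus two and holomorphic 1-forms
$$\psi_1=\eta^1+i\eta^2,\qquad \psi_2=\eta^3-i\eta^4,\qquad \frac i2\int_{C_0}\psi_j\wedge\bar\psi_k=\delta_{jk}.$$
They have no common zero, so $h=\sum(\eta^i)^2$ is a metric. Its area form is $dA=\eta^1\wedge\eta^2-\eta^3\wedge\eta^4$. Put $\eta=(\eta^1+i\eta^3,\ \eta^2+i\eta^4):TC_0\to\C^2$, and let $\omega_0$ be the standard K\"ahler form of $\C^2$. The identity $\psi_1\wedge\psi_2=0$ gives
\begin{equation}\label{flat}
\eta^*\omega_0=0,\qquad \eta^*(dz_1\wedge dz_2)=dA .
\end{equation}
Together with the normalization it also gives
\begin{equation}\label{periods}
\int\eta^1\wedge\eta^2=1,\qquad\int\eta^3\wedge\eta^4=-1,\qquad\int\eta^i\wedge\eta^j=0\quad(i\le2<j).
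\end{equation}
We will use repeatedly that
\begin{equation}\label{coexact}
\int_{C_0}\lambda\wedge *df=0\quad\mbox{for every coclosed 1-form }\lambda\mbox{ and every function }f .
\end{equation}

Let $\mathfrak g$ be the Lie algebra of smooth vector fields on $E$ which preserve $\mu$. A $\mathfrak g$-valued form will mean a finite sum of terms $\lambda\otimes V$, where $\lambda$ is a form on $C_0$ and $V\in\mathfrak g$. The bracket is $[\lambda\otimes V,\lambda'\otimes V']=\lambda\wedge\lambda'\otimes[V,V']$.

\begin{lemma}
Let $\Phi_1=\sum\eta^i\otimes X_i$. There are coexact $\mathfrak g$-valued 1-forms $\Phi_2,\Phi_3,\dots$ such that
$$d\Phi_k+\frac12\sum_{i+j=k}[\Phi_i,\Phi_j]=0 .$$
\end{lemma}
\pf
A 2-form with integral zero is the differential of a coexact form. So it is enough to check, inductively, that the sum has integral zero. For $k=2$ we have $\frac12\int[\Phi_1,\Phi_1]=[X_1,X_2]-[X_3,X_4]=0$ by (\ref{periods}) and (\ref{bracket}). For $k\geq3$, each term has one coexact factor and the other factor is coclosed, so (\ref{coexact}) applies.
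\QED

Fix $n=660$. For small $\delta>0$ put
$$\Phi=\sum_{k=1}^{n-1}\delta^k\Phi_k .$$
We regard $\Phi$ as a connection on $C_0\times E\to C_0$, whose horizontal sections are the solutions of $dw=\Phi(w)$. Its curvature $d\Phi+\frac12[\Phi,\Phi]$ is $O(\delta^n)$. If $\beta$ is a 2-form on $E$ and $e\in E$, let $\beta_e(\Phi,\Phi)$ be the 2-form on $C_0$ obtained by pulling $\beta_e$ back by $\Phi(e):TC_0\to T_eE$.

\begin{lemma}
{\rm(a)} $\Phi_2$ is tangent to the fibers of $E\to Y$, and $\alpha(\Phi_k)=0$ for $k\le3$.

\noindent{\rm(b)} For every 2-form $\beta$ on $E$ and every $e\in E$,
$$\int_{C_0}\beta_e(\Phi,\Phi)=\delta^2\big(\beta_e(X_1,X_2)-\beta_e(X_3,X_4)\big).$$
If $\beta$ is pulled back from $N$, the right side has $\mu$-integral zero.
\end{lemma}
\pf
(a) Clearly $\alpha(\Phi_1)=0$. Fix $e$. The projection of $\Phi_2(e)$ to $TY$ is a coexact form on $C_0$ with values in a fixed vector space. It is also closed. Indeed $d\Phi_2=-\sum_{i<j}\eta^i\wedge\eta^j\otimes[X_i,X_j]$ is vertical over $N$, and its $\alpha$ component is $-\eta^*\omega_0=0$ because $\alpha([X_i,X_j])=\omega(X_i,X_j)$. Hence the projection vanishes.

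If $V$ is tangent to the fibers of $E\to Y$, then $\alpha([X_i,V])=\omega(X_i,V)=0$. Since $d\Phi_3=-[\Phi_1,\Phi_2]$, the coexact form $\alpha_e(\Phi_3)$ is closed. So it is zero.

(b) By (\ref{coexact}) only $\Phi_1$ contributes, and (\ref{periods}) gives the formula. If $\beta$ comes from $N$, the right side changes sign when $(e_1,e_2)$ is replaced by $(Je_1,Je_2)$.
\QED

For a path $\gamma$ in $C_0$, or in a cover of $C_0$, let $P_\gamma:E\to E$ be the parallel transport of $\Phi$. It preserves $\mu$, depends smoothly on $\delta$, and is the identity when $\delta=0$. Its variation under a homotopy of paths is an integral of the curvature. So homotopic paths have the same transport up to $O(\delta^n)$, with all derivatives.

The commutator of two families of diffeomorphisms of the forms ${\rm id}+O(\delta^i)$ and ${\rm id}+O(\delta^j)$ is ${\rm id}+O(\delta^{i+j})$. Therefore, if $\Gamma$ is the $n$-th term of the lower central series of $\pi_1(C_0)$, then
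\begin{equation}\label{trivial}
P_\gamma={\rm id}+O(\delta^n)\qquad\mbox{for each }\gamma\in\Gamma .
\end{equation}

\begin{lemma}
There is a connected finite cover $C\to C_0$ with standard generators $a_1,b_1,\dots,a_r,b_r$ of $\pi_1(C)$ whose last seven pairs lie in $\Gamma$.
\end{lemma}
\pf
Let $\hat C$ be the cover of $C_0$ with fundamental group $\Gamma$. Its deck group is finitely generated and nilpotent, and it maps onto $\Z^4$. A finitely generated group with more than one end is virtually cyclic or contains a free group of rank two \cite{St}. So the deck group, and hence $\hat C$, has one end. A surface of genus zero with one end is a plane \cite{Ri}, but $\Gamma\neq1$. Thus $\hat C$ contains a torus with a disk removed.

Join seven disjoint translates of it by bands. This gives a compact subsurface $H$ of genus seven with one boundary circle. Finitely generated nilpotent groups are residually finite, so $H$ embeds in a finite cover $C$ of $C_0$. Choose standard generators whose last seven pairs are loops in $H$.
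\QED

The cover $C$ is fixed from now on. We choose the generators so that the relator $\prod[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$, is the oriented boundary of a fundamental polygon.

\section{The perturbation of almost horizontal surfaces}

We pull $h,\eta,\Phi$ back to every cover of $C_0$, and we fix embeddings of $E,Y,N$ in Euclidean spaces. For smooth objects on a cover, $O(\delta^j)$ means that each $C^k$ norm is at most $c_k\delta^j$. A function is called uniformly smooth if each of its $C^k$ norms is bounded. All constants are independent of $\delta$ and of the cover.

\begin{definition}
Suppose that for every small $\delta>0$ we are given a finite unbranched cover $\Sigma\to C_0$ and a smooth map $w:\Sigma\to E$. The maps are called almost horizontal if $dw=\Phi(w)+O(\delta^5)$.
\end{definition}

\begin{theorem}
Let $w:\Sigma\to E$ be almost horizontal. For small $\delta$ there is a Lagrangian minimal immersion $v:\Sigma\to N$ with $\|v-\pi w\|_{C^1}=O(\delta^2)$.
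\end{theorem}
\pf
Induction on the number of derivatives gives $dw=O(\delta)$. Let $u:\Sigma\to Y$ be the projection of $w$. By Lemma~4(a) and (\ref{flat}),
\begin{equation}\label{expand}
\begin{aligned}
d(\pi w)&=\delta\,w\eta+O(\delta^3),\\
u^*\alpha&=\delta^4a(w,x)+O(\delta^5),\\
u^*\Omega&=\delta^2\big(1+\delta^2Q(w,x)+O(\delta^3)\big)\,dA .
\end{aligned}
\end{equation}
Here $w\eta$ is the composition of $\eta$ with the frame $w(x)$. The 1-form $a(e,\cdot)$ and the complex function $Q(e,\cdot)$ on $C_0$ are smooth in $e$ and independent of $\delta$. Comparing the coefficients of $\delta^4$ in Lemma~4(b) gives
\begin{equation}\label{mean}
\int_{C_0}Q(e,\cdot)\,dA=0\qquad\mbox{for every }e .
\end{equation}

\medskip\noindent{\it Step 1. The nearby maps on which $\alpha$ vanishes.}
Moser's argument, applied to the exponential maps, gives Darboux charts $T_pN\supset B_p\to N$ which depend smoothly on $p$, send $0$ to $p$, and have the identity as differential at $0$. For $y\in Y$ over $p$, lift this chart horizontally along rays to a map ${\cal E}_y:B_p\to Y$ with ${\cal E}_y(0)=y$. On a Lagrangian subspace of $T_pN$ the form ${\cal E}_y^*\alpha$ is closed and vanishes along rays, so it is zero. Define
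$$\Psi(x,\xi)={\cal E}_{u(x)}\big(\delta\,Jw(x)\eta(\xi)\big),\qquad \xi\in T_x\Sigma,\ |\xi|\le1 .$$
Then $d\Psi=O(\delta)$. By (\ref{flat}), $\Psi^*\alpha$ vanishes on the fibers of $T\Sigma$. So $\Psi^*\alpha=\delta^2\Lambda$, where $\Lambda=\sum\Lambda_j(x,\xi)\,dx^j$. By (\ref{structure}),
$$\frac{\partial\Lambda_j}{\partial\xi^i}=-\delta^{-2}\,\omega\Big(\frac{\partial\Psi}{\partial\xi^i},\frac{\partial\Psi}{\partial x^j}\Big).$$
With (\ref{expand}) this shows that $\Lambda$ is uniformly smooth and
$$\Lambda(x,0)=\delta^2a+O(\delta^3),\qquad \frac{\partial\Lambda_j}{\partial\xi^i}(x,0)=h_{ij}+O(\delta^2).$$
For covectors $\zeta$ in a ball of fixed small radius, the equation $\Lambda(x,\xi)=-\zeta$ therefore has a uniformly smooth solution $\xi=\Xi(x,\zeta)$. Identifying vectors and covectors by $h$, we have
\begin{equation}\label{Xi}
\Xi(x,0)=-\delta^2a+O(\delta^3),\qquad \partial_\zeta\Xi(x,0)=-{\rm id}+O(\delta^2).
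\end{equation}
For a function $f$ on $\Sigma$ with small $C^2$ norm, put
$$u_f(x)=R_{\delta^2f(x)}\Psi\big(x,\Xi(x,df)\big).$$
Then $u_f^*\alpha=\delta^2(df+\Lambda)=0$.

\medskip\noindent{\it Step 2. The phase of $\Omega$.}
For a vector field $\xi$ on $\Sigma$, the pull back of $\Omega$ by $x\mapsto\Psi(x,\xi(x))$ has the form $\delta^2D(x,\xi,\nabla\xi)\,dA$, with $D$ uniformly smooth. The value $D(x,0,0)$ is given by (\ref{expand}). To linearize at $\xi=0$, apply Cartan's formula to the horizontal lift $V$ of $\delta Jw\eta(\xi)$. Since $\Omega$ has type $(2,0)$, (\ref{flat}) and (\ref{expand}) give
$$u^*(\iota_V\Omega)=i\delta^2\,\iota_\xi dA+O(\delta^4)\,\xi,\qquad
u^*(\iota_Vd\Omega)=-i\,u^*(\alpha\wedge\iota_V\Omega)=O(\delta^6)\,\xi .$$
So the linearization of $D$ is $i\,{\rm div}\,\xi$ plus a first order operator with coefficients $O(\delta^2)$.

By (\ref{structure}), $u_f^*\Omega$ is a positive multiple of $e^{i\theta(f)}dA$, where
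$$\theta(f)=\delta^2f+G(x,\nabla f,\nabla^2f)$$
and $G$ is the argument of $D$ at $\xi=\Xi(x,df)$. The function $G$ is uniformly smooth for $\nabla f$ and $\nabla^2f$ in a fixed small ball. By (\ref{Xi}), its linearization at $f=0$ is $-\Delta$ plus an operator with coefficients $O(\delta^2)$. A derivative which falls on $w$ gains a factor $\delta$, so
$$G(x,0,0)=\delta^2q(w,x)+O(\delta^3),\qquad q(e,\cdot)={\rm Im}\,Q(e,\cdot)-{\rm div}\,a(e,\cdot).$$
By (\ref{mean}), $q(e,\cdot)$ has integral zero on $C_0$. Solve $\Delta\varphi(e,\cdot)=q(e,\cdot)$ on $C_0$, smoothly in $e$, and put $f_0(x)=\delta^2\varphi(w(x),x)$. Then $\Delta f_0=\delta^2q(w,x)+O(\delta^3)$, and therefore
\begin{equation}\label{error}
\theta(f_0)=O(\delta^3).
\end{equation}

\medskip\noindent{\it Step 3. The exact solution.}
Let $\cal B$ be the closed ball of a fixed small radius about $0$ in $C^{2,1/2}(\Sigma)$. For $f_1\in\cal B$,
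$$\theta(f_0+f_1)=\theta(f_0)+\delta^2f_1-L_{f_1}f_1 ,$$
where $L_{f_1}$ is the average of the linearizations of $-G$ along the segment from $f_0$ to $f_0+f_1$. This operator is uniformly elliptic, has uniformly bounded $C^{1/2}$ coefficients, and has no term of order zero. Hence
$$(L_{f_1}-\delta^2)F=\theta(f_0)$$
has a unique solution $F\in C^{2,1/2}$. The maximum principle and (\ref{error}) give
$$\sup|F|\le\delta^{-2}\sup|\theta(f_0)|=O(\delta).$$
The interior Schauder estimate \cite[Chapter 6]{GT}, on disks of a fixed radius, then gives $\|F\|_{C^{2,1/2}}=O(\delta)$. Its constant does not depend on $\Sigma$, which is locally isometric to $C_0$.

Thus $f_1\mapsto F$ maps $\cal B$ into itself for small $\delta$. In the $C^2$ topology $\cal B$ is compact and convex. The map is continuous in this topology, by compactness and the uniqueness of $F$. Schauder's fixed point theorem gives $f=f_0+f_1$ with $\theta(f)=0$ and $\|f\|_{C^{2,1/2}}=O(\delta)$. By elliptic regularity $f$ is smooth.

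By Lemma~1, $v=\pi u_f$ is a Lagrangian minimal immersion. The $C^1$ norm of $\Xi(x,df)$ is $O(\delta)$, and the estimate for $v-\pi w$ follows from the definition of $\Psi$.
\QED

\section{The factorization of permutations}

We will use three scales,
$$\tau=\delta^5,\qquad\tau_1=\tau^{11},\qquad\ve=\tau_1^{12}=\delta^n .$$
Permutations act on the right. Let $S$ be a finite set with a map $p:S\to E$. The {\it displacement} of a permutation $\sigma$ of $S$ is $\max_s d(p(s),p(s\sigma))$. We call $\sigma$ {\it local} if the image under $p$ of each of its cycles has diameter $O(\tau_1)$.

If $\sigma$ has displacement $O(\delta)$, the short geodesics from $p(s)$ to $p(s\sigma)$ add up to a 1-cycle. Its class in $H_1(E,\Z)$ is the {\it flux} of $\sigma$. Small geodesic triangles bound, so the flux is additive on products of a bounded number of such permutations. It vanishes on local permutations.

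\begin{lemma}
There are a cyclically ordered finite set $S_0$ with $|S_0|\geq1/\ve$ and a map $p:S_0\to E$ with the following properties.

\noindent{\rm(a)} Consecutive elements have images at distance $O(\ve)$.

\noindent{\rm(b)} The average of a Lipschitz function $F$ over the points $p(s)$ differs from $\int F\,d\mu$ by $O(\ve\,{\rm Lip}\,F)$.

\noindent{\rm(c)} A ball of radius $\rho\in[\tau_1,\tau]$ contains $p(s)$ for at least $c\rho^8|S_0|$ elements $s$, where $c>0$ is fixed.

\noindent{\rm(d)} For each of the fixed loops $\gamma=a_i,b_i$ there is a permutation $\sigma$ with $d(p(s\sigma),P_\gamma p(s))=O(\ve)$ for all $s$.
\end{lemma}
\pf
Cover $E$ by balls of radius $\ve$. List them cyclically, with repetitions, so that consecutive balls meet. Partition $E$ into Borel sets of positive measure, one inside each ball of the list. Now cut these sets, in order, into pieces $E_s$ of equal measure $1/|S_0|$. If $|S_0|$ is large, each piece lies in two consecutive balls. Choose $p(s)\in E_s$. Then (a), (b) and (c) hold.

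Since $P_\gamma$ preserves $\mu$, any $k$ of the sets $P_\gamma E_s$ meet at least $k$ of the sets $E_s$. Hall's marriage theorem gives $\sigma$ such that $P_\gamma E_s$ meets $E_{s\sigma}$ for all $s$ \cite{Lax}. This proves (d), as $P_\gamma$ is uniformly Lipschitz.
\QED

In the next two lemmas we use formal simplices $[x,y]$ and $[x,y,z]$ with vertices in $E$. They are alternating in their vertices and are zero if a vertex is repeated.

\begin{lemma}
Let $z$ be a sum of $m$ formal edges of length $O(\tau_1)$. Assume that the corresponding short geodesics form a null-homologous cycle. Then $z$ is the boundary of a sum of $O(m\tau_1^{-2})$ formal triangles of diameter $O(\tau_1)$.
\end{lemma}
\pf
Fix a finite subset of $E$, independent of $\delta$, whose mesh is much smaller than the convexity radius. Move each vertex to a nearest point of this subset. This changes the geodesic cycle by the boundary of $2m$ geodesic triangles.

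The null-homologous cycles made of short geodesics between points of the subset form a free abelian group of finite rank. Fix a basis, and a Lipschitz singular 2-chain bounding each basis element. Our cycle has coordinates $O(m)$ in this basis. Hence the original cycle bounds a sum of $O(m)$ singular simplices with uniformly bounded Lipschitz constants.

Let $M=\lceil1/\tau_1\rceil$. Subdivide each simplex into $M^2$ congruent triangles and keep only their vertices. The boundary of the resulting formal chain is $z$ with every edge divided into $M$ parts. A fan of at most $M$ triangles along each edge restores $z$.
\QED

\begin{lemma}
For small $\delta$, a permutation $\sigma$ of $S_0$ with displacement $O(\ve)$ and zero flux is a product of four local permutations.
\end{lemma}
\pf
In the Euclidean space containing $E$, take a random translate of the cubical grid of side $\tau_1$. The probability that $p(s)$ and $p(s\sigma)$ lie in different cubes is $O(\ve/\tau_1)$. Fix a translate for which this happens for only $m=O(|S_0|\ve/\tau_1)$ elements $s$. There is a permutation $\sigma_1$ which preserves the cubes and agrees with $\sigma$ on all other elements. It is local. The permutation $\sigma'=\sigma\sigma_1^{-1}$ has zero flux and displacement $O(\tau_1)$, and its support $T$ has at most $m$ elements.

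Let $z=\sum_{s\in T}[p(s),p(s\sigma')]$. By Lemma~7, $-z$ is the boundary of a sum of $O(|S_0|\tau_1^9)$ triangles of diameter $O(\tau_1)$. For each triangle $[x_1,x_2,x_3]$ of the sum, choose $s_1,s_2,s_3\in S_0\setminus T$ with $d(p(s_j),x_j)\le\tau_1$. By Lemma~6(c), all the chosen elements can be taken distinct. Give $s_j$ the label $\ell(s_j)=x_j$, and put $\ell(s)=p(s)$ on $T$. Let $t$ be the product of the disjoint 3-cycles $(s_1\,s_2\,s_3)$. It is local. The permutation $\kappa=\sigma't$ moves only labeled elements, and
$$\sum_{s\ {\rm labeled}}[\ell(s),\ell(s\kappa)]=0 .$$
So the elements with $\ell(s\kappa)\neq\ell(s)$ split into pairs $\{s,s'\}$ such that $\ell(s\kappa)=\ell(s')$ and $\ell(s'\kappa)=\ell(s)$. The involution $\iota$ which exchanges the members of each pair is local. The permutation $\iota\kappa$ preserves the labels, so it is local too. Finally $\sigma=\iota\,(\iota\kappa)\,t^{-1}\sigma_1$.
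\QED

Now put $S=S_0\times\{0,1\}$ and $p(s,i)=p(s)$. Then $S$ also satisfies (a), (b) and (c) of Lemma~6. A permutation of $S_0$ acts on $S$ through the first factor.

\begin{lemma}
A local permutation $\sigma$ of $S_0$ acts on $S$ as a commutator of two permutations with displacement $O(\tau_1)$.
\end{lemma}
\pf
Reflecting each cycle of $\sigma$ gives an involution $\kappa$ with $\kappa\sigma^{-1}\kappa=\sigma$. Put $(s,0)a=(s\sigma,0)$, $(s,1)a=(s,1)$ and $(s,i)b=(s\kappa,1-i)$. Then $(s,i)[a,b]=(s\sigma,i)$.
\QED

\section{The construction of closed almost horizontal surfaces}

Let $\tilde C$ be the universal cover of $C$, with base point $x_0$, and let $\cal F$ be the fundamental polygon. For $x\in\tilde C$ let $w_e(x)$ be the parallel transport of $e\in E$ along the hyperbolic geodesic from $x_0$ to $x$. For fixed $x$, the map $e\mapsto w_e(x)$ preserves $\mu$. On compact subsets of $\tilde C$, and for each fixed $\gamma\in\pi_1(C)$, the curvature estimate gives
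\begin{equation}\label{radial}
dw_e=\Phi(w_e)+O(\ve),\qquad w_e(\gamma x)=w_{P_\gamma e}(x)+O(\ve).
\end{equation}
A right action of $\pi_1(C)$ on $S$ defines an unbranched cover $\Sigma$ of $C$, possibly disconnected. It is the quotient of $S\times\tilde C$ by the relation $(s\gamma,x)\sim(s,\gamma x)$, and it is the union of the polygons $\{s\}\times\cal F$.

\begin{lemma}
Let $\ve\le\rho\le\tau$. Assume that the action satisfies
\begin{equation}\label{follow}
d(p(s\gamma),P_\gamma p(s))=O(\rho)
\end{equation}
for all $s\in S$ and all the generators $\gamma=a_i,b_i$. Then there is a smooth map $w:\Sigma\to E$ with $w(s,x)=w_{p(s)}(x)+O(\rho)$ for $x\in\cal F$. In particular $w$ is almost horizontal.
\end{lemma}
\pf
Choose a smooth function $\chi\geq0$ on $\tilde C$, with compact support, whose translates add up to one. Let $w(s,x)$ be the nearest point of $E$ to
$$\sum_{\gamma\in\pi_1(C)}\chi(\gamma^{-1}x)\,w_{p(s\gamma)}(\gamma^{-1}x).$$
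This expression is well defined on $\Sigma$. For $x\in\cal F$ it involves only a fixed finite set of $\gamma$, and (\ref{follow}) holds for these as well. By (\ref{radial}), $w_{p(s\gamma)}(\gamma^{-1}x)=w_{p(s)}(x)+O(\rho)$ for each of them. This proves the estimate, and (\ref{radial}) then gives $dw=\Phi(w)+O(\delta^5)$.
\QED

The homology class of $w$ can be read from the permutations. Let $W$ be a product of consecutive factors $[a_i,b_i]$ of the relator which acts trivially on $S$. Starting from $s$ and following the letters of $W$, we obtain a closed geodesic polygon in $E$ of diameter $O(\delta)$. Fill it by a disk in a small convex ball. Each edge occurs once in each direction, so the sum of these disks over $s\in S$ is a cycle. Denote its class by $\langle W\rangle\in H_2(E,\Z)$.

If $W=W'W''$ and both factors act trivially, every polygon splits at $p(s)$, and $\langle W\rangle=\langle W'\rangle+\langle W''\rangle$. The map $w$ sends $\{s\}\times\cal F$ into an $O(\delta)$ neighborhood of $p(s)$. Hence $w_*[\Sigma]$ is the class of the whole relator.

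\begin{lemma}
Fix $Z_1,\dots,Z_l\in H_2(E,\Z)$, and let $n_j$ be integers with $\sum|n_j|=O(\tau_1|S|)$. For small $\delta$ there are permutations $a,b,a',b'$ of $S$ with displacement $O(\tau)$ such that $W=[a,b][a',b']$ acts trivially and $\langle W\rangle=\sum n_jZ_j$.
\end{lemma}
\pf
Take unit squares indexed by $\Z/(2k-1)$. Let the right neighbor of square $i$ be $i+1$ and its upper neighbor be $-i$. The commutator of these two permutations is $i\mapsto i+2$, which is a single cycle. So the squares form a closed oriented surface with one vertex, and its genus is $k$. The same computation shows that a cycle of odd length is a commutator of permutations of its support.

Every class in $H_2(E,\Z)$ is represented by a map from a closed connected oriented surface of genus at least two. So we can represent each of the classes $\pm Z_j$ by a fixed Lipschitz map from one of the square-tiled surfaces above. Subdivide every square into $\lceil1/\tau\rceil^2$ small squares. Let $a$ and $b$ send a small square to its right and upper neighbors. Then $[a,b]$ is a cycle of length $2k-1$, supported on the small squares whose upper right corner is the original vertex. Write its inverse as $[a',b']$, where $a'$ and $b'$ permute only these squares.

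Take $|n_j|$ copies of the surface for ${\rm sign}(n_j)Z_j$, for every $j$. The total number of small squares is $O(\tau^{-2}\tau_1|S|)=O(\tau^9|S|)$. By Lemma~6(c) we can identify them with distinct elements $s\in S$, so that $p(s)$ is within $\tau$ of the image of the center of the square. Extend the four permutations by the identity. They have displacement $O(\tau)$, and $W$ acts trivially.

For a square outside the support of $[a,b]$, the polygon of $W$ is the boundary of the dual cell at its upper right corner. On each copy, the remaining polygons lie in one ball of radius $O(\tau)$, and their sum is the boundary of the dual cell at the original vertex. So each copy contributes the class of its map to $\langle W\rangle$.
\QED

\begin{theorem}
If $c_1(N)[A]=0$, there are almost horizontal maps $w:\Sigma\to E$ with $\Sigma$ connected and $(\pi w)_*[\Sigma]=[A]$. They become equidistributed in $E\times C_0$ as $\delta\to0$. That is, the image of the normalized area of $\Sigma$ converges weakly to the product of $\mu$ and the normalized area of $C_0$.
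\end{theorem}
\pf
We define an action of $\pi_1(C)$ on $S$ in three steps. By Lemma~5 and (\ref{trivial}), condition (\ref{follow}) for the last seven pairs of generators just says that their displacement is $O(\rho)$.

\medskip\noindent{\it Step 1. The relation.}
For $i\le r-7$, let $a_i$ and $b_i$ act on $S_0$ by the permutations of Lemma~6(d). Put $W_0=\prod_{i\le r-7}[a_i,b_i]$. In $\pi_1(C)$ this word is the inverse of the product of the last seven commutators, so it lies in $\Gamma$. By (\ref{trivial}) and Lemma~6(d), its permutation has displacement $O(\ve)$. Its flux is zero, since it is a product of commutators of permutations with displacement $O(\delta)$.

By Lemmas 8 and 9, the inverse of this permutation acts on $S$ as a product of four commutators of permutations with displacement $O(\tau_1)$. Assign these to the pairs $a_i,b_i$ with $r-6\le i\le r-3$. For the moment let the last three pairs act trivially. We now have an action of $\pi_1(C)$ which satisfies (\ref{follow}) with $\rho=\tau_1$. Let $w':\Sigma'\to E$ be the map of Lemma~10, and put $[A']=(\pi w')_*[\Sigma']$.

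\medskip\noindent{\it Step 2. The homology class.}
Let $\beta$ be a fixed closed 2-form on $N$. By Lemma~10 and Lemma~6(b),
$$\frac1{|S|}\int_{\Sigma'}w'^*\beta=\frac1{|S|}\sum_{s\in S}\int_{\cal F}w_{p(s)}^*\beta+O(\tau_1)
=\int_E\int_{\cal F}w_e^*\beta\;d\mu(e)+O(\tau_1).$$
Now use (\ref{radial}) and the fact that $e\mapsto w_e(x)$ preserves $\mu$. Up to $O(\ve)$, the double integral equals
$$\int_E\int_C\beta_e(\Phi,\Phi)\,d\mu(e),$$
which is zero by Lemma~4(b). So the image of $[A']$ in real homology has norm $O(\tau_1|S|)$.

By Lemma~2, both $[A]$ and $[A']$ lie in the image of $H_2(E,\Z)$. Fix generators $Z_1,\dots,Z_l$ of $H_2(E,\Z)$. The torsion of $H_2(N,\Z)$ is finite and $\tau_1|S|\geq1$, so
$$[A]-[A']=\sum n_j\,\pi_*Z_j\qquad\mbox{with}\qquad\sum|n_j|=O(\tau_1|S|).$$
Redefine $a_{r-2},b_{r-2},a_{r-1},b_{r-1}$ to be the four permutations given by Lemma~11. The relation still holds, and the class of the relator now projects to $[A]$.

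\medskip\noindent{\it Step 3. Connectedness.}
Let $a_r$ act by the cyclic order of $S$, and let $b_r$ act trivially. The displacement of $a_r$ is $O(\ve)$. The commutator $[a_r,b_r]$ acts trivially, and its polygons are degenerate, so its class is zero.

The resulting action is transitive and satisfies (\ref{follow}) with $\rho=\tau$. Lemma~10 gives an almost horizontal map $w:\Sigma\to E$ with $\Sigma$ connected and $(\pi w)_*[\Sigma]=[A]$. On $\{s\}\times\cal F$ we have $w=p(s)+O(\delta)$, and the equidistribution follows from Lemma~6(b).
\QED

\section{The main theorem}

Let $\cal L$ be the bundle of oriented Lagrangian planes in $TN$. Let $\nu$ be the probability measure on $\cal L$ determined by the volume of $N$ and the $U(2)$-invariant measure on the fibers. We say that the tangent planes of Lagrangian immersions $v_i:\Sigma_i\to N$ become equidistributed if
$$\frac1{{\rm area}(v_i)}\int_{\Sigma_i}F\big(dv_i(T_x\Sigma_i)\big)\,dA_{v_i}\longrightarrow\int_{\cal L}F\,d\nu$$
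for every continuous function $F$ on $\cal L$.

\begin{theorem}
Let $(N,g)$ be a K\"ahler-Einstein surface with negative first Chern class. A class $[A]\in H_2(N,\Z)$ is represented by a Lagrangian minimal immersion of a closed connected oriented surface if and only if $c_1(N)[A]=0$. Every such class contains a sequence of these immersions whose tangent planes become equidistributed in the bundle of oriented Lagrangian planes.
\end{theorem}
\pf
The condition is necessary because $\omega$ represents $-2\pi c_1(N)$.

Assume that it holds. Let $w:\Sigma\to E$ be given by Theorem~2, and let $v:\Sigma\to N$ be the Lagrangian minimal immersion of Theorem~1. For small $\delta$ the map $v$ is homotopic to $\pi w$, so it represents $[A]$.

By (\ref{expand}), $dv=\delta\,w\eta+O(\delta^2)$ uniformly. So the area form of $v$ is $\delta^2(1+O(\delta))\,dA$, and its tangent plane at $x$ is within $O(\delta)$ of $w(x)\eta(T_x\Sigma)$. For each oriented Lagrangian plane $\Pi\subset\C^2$, the map $e\mapsto e\Pi$ sends $\mu$ to $\nu$, because $U(2)$ acts transitively on such planes and preserves $\mu$. The last assertion now follows from the equidistribution in Theorem~2, along any sequence $\delta\to0$.
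\QED

The first consequence contains Lee's theorem, since the first Chern class is constant along a deformation.

\begin{corollary}
Let $g_0$ and $g$ be K\"ahler-Einstein metrics of negative scalar curvature on the same closed 4-manifold, whose complex structures have the same first Chern class. If $[A]$ is represented by a finite union of branched Lagrangian surfaces for $g_0$, then it is represented by a connected immersed Lagrangian minimal surface for $g$.
\end{corollary}

The tangent planes of finitely many closed surfaces cannot be dense in $\cal L$. So we also obtain:

\begin{corollary}
Every class annihilated by $c_1(N)$, including zero and every torsion class, contains infinitely many connected immersed Lagrangian minimal surfaces with distinct images. Their tangent planes are dense in $\cal L$.
\end{corollary}

This applies, for instance, to every compact quotient of the complex hyperbolic plane. These quotients also show that ``immersed'' cannot be replaced by ``embedded''. An embedded oriented Lagrangian surface satisfies $[A]\cdot[A]=-\chi(\Sigma)$, and the Gauss equation gives $\chi(\Sigma)<0$ for a minimal surface in negative curvature. So in such a quotient no class with $[A]\cdot[A]\le0$ has an embedded Lagrangian minimal representative.

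The surfaces we construct have very large genus and area. Theorem~3 does not determine the least genus in a class, nor whether the area minimizers of \cite{SW} are free of cone points when $c_1<0$.

\end{document}
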